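\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[A Liouville theorem for Hartree equations]{A Liouville theorem for Hartree equations of every order on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive solutions of CR covariant Hartree equations of every order on the Heisenberg group, with no assumption on energy, decay or symmetry. At the conformal exponents they are the standard bubbles, and below these exponents there are none. The same is proved for a class of coupled systems of Schr\"odinger type.
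\end{abstract}
\maketitle

\section{Introduction}

The positive solutions of $-\Delta u=u^{p}$ on $\RR^{N}$ are completely known for $1<p\leq\frac{N+2}{N-2}$. There are none below the critical exponent \cite{GS}, and at the critical exponent they are the standard bubbles \cite{CGS}. Reflection methods extend this to integral equations \cite{CLO,L} and to the critical Hartree (or Choquard) equation \cite{DY}. For Hartree equations of arbitrary order one has the following result of Dai, Liu and Qin \cite{DLQ}, which we quote in integral form.

\begin{theorem}\label{euc}
Let $0<\lambda,\mu<N$, $0<p\leq\frac{2N-\mu}{\lambda}$ and $0<q\leq\frac{2N-\lambda-\mu}{\lambda}$. If $u$ is a positive continuous solution of
\[
u=|x|^{-\lambda}\ast\big((|x|^{-\mu}\ast u^{p})u^{q}\big)\quad\text{on }\RR^{N},
\]
then $p$ and $q$ take their largest values, and $u=\alpha(1+|x|^{2})^{-\lambda/2}$ up to translation and dilation.
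\end{theorem}

We study the same question on the Heisenberg group $\HH^{n}=\CC^{n}\times\RR$, $n\geq1$. The product is $(z',t')(z,t)=(z+z',t+t'+2\operatorname{Im}z\cdot\bar z')$ and the homogeneous dimension is $Q=2n+2$. Let $\Delta_{b}$ be the sub-Laplacian and $d$ the left invariant distance with $d((z,t),0)^{4}=|z|^{4}+t^{2}$. For $0<\lambda<Q$ set
\[
I_{\lambda}f(x)=\int_{\HH^{n}}d(x,y)^{-\lambda}f(y)\,dy .
\]
Up to a constant, $I_{\lambda}$ inverts the CR covariant operator of order $Q-\lambda$, which is $-\Delta_{b}$ when $\lambda=Q-2$. By a \emph{bubble} we mean a translate of a dilate of $\big((1+|z|^{2})^{2}+t^{2}\big)^{-1}$.

Reflections in hyperplanes are not symmetries of $\HH^{n}$, so the Euclidean proofs do not carry over. For the local equation the answer is nevertheless known.

\begin{theorem}
Let $u$ be a positive solution of $-\Delta_{b}u=u^{p}$ on $\HH^{n}$, where $1<p\leq\frac{Q+2}{Q-2}$. Then $p=\frac{Q+2}{Q-2}$ and $u=\alpha\beta^{n/2}$ for some $\alpha>0$ and some bubble $\beta$.
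\end{theorem}

Jerison and Lee \cite{JL} treated critical solutions of finite energy by means of a divergence identity. The subcritical case is due to Ma and Ou \cite{MO}. The energy assumption was removed by Catino, Li, Monticelli and Roncoroni \cite{CLMR} for $n=1$, and by J.~Li \cite{Li} and Li, Liu and Ma \cite{LLM} for $n\geq2$. All these proofs use the Jerison--Lee identity, which is tied to the local second order equation.

Less is known for nonlocal equations. Frank and Lieb \cite{FL} found the optimizers of the conformal Hardy--Littlewood--Sobolev inequality on $\HH^{n}$. This determines the least energy solutions of the critical Hartree equation; see \cite{CW} and its references for their nondegeneracy and stability. The work closest to ours is the preprint \cite{ZWZLX} of Zhang, Wang, Zheng, Li and Xu. Using moving planes in integral form, it states uniqueness for the Hartree equation when the order is two and both exponents are critical. We do not use that result.

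Our aim is to prove the full analogue of Theorem \ref{euc}. It is a special case of a theorem on the system
\begin{equation}\label{sys}
u_{i}=\kappa_{i}+I_{\lambda_{i}}f_{i},\qquad f_{i}=c_{i}\,u_{1}^{p_{i1}}u_{2}^{p_{i2}},\qquad i=1,2,
\end{equation}
where $\kappa_{i}\geq0$ and $c_{i}>0$ are constants, $0<\lambda_{i}<Q$, and
\begin{equation}\label{hyp}
p_{11},p_{12},p_{21}>0,\qquad p_{22}\geq0,\qquad p_{i1}\lambda_{1}+p_{i2}\lambda_{2}\leq2Q-\lambda_{i}\quad(i=1,2).
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{hyp}, and let $(u_{1},u_{2})$ be a positive continuous solution of \eqref{sys} on $\HH^{n}$. Then
\begin{itemize}
\item $p_{i1}\lambda_{1}+p_{i2}\lambda_{2}=2Q-\lambda_{i}$ and $\kappa_{i}=0$ for $i=1,2$;
\item there are a bubble $\beta$ and constants $\alpha_{i}>0$ such that $u_{i}=\alpha_{i}\beta^{\lambda_{i}/4}$.
\end{itemize}
\end{theorem}

Taking $u_{1}=u$ and $u_{2}=I_{\mu}u^{p}$ gives the result for Hartree equations.

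\begin{corollary}
Let $0<\lambda,\mu<Q$, $0<p\leq\frac{2Q-\mu}{\lambda}$ and $0<q\leq\frac{2Q-\lambda-\mu}{\lambda}$. If $u$ is a positive continuous solution of $u=I_{\lambda}\big((I_{\mu}u^{p})u^{q}\big)$ on $\HH^{n}$, then $p$ and $q$ take their largest values and $u=\alpha\beta^{\lambda/4}$ for a bubble $\beta$.
\end{corollary}

A positive $C^{2}$ function with $-\Delta_{b}u=f\geq0$ has the form $u=\kappa+cI_{Q-2}f$ with $\kappa\geq0$ and $c=c(n)>0$; see the proof of \cite[Theorem 3.1]{Li}. So, in the stated ranges, Theorem \ref{main} covers all positive classical solutions of $-\Delta_{b}u=(I_{\mu}u^{p})u^{q}$ and of the Schr\"odinger system $-\Delta_{b}u_{i}=u_{1}^{p_{i1}}u_{2}^{p_{i2}}$. To our knowledge the results for orders other than two, for the full subcritical range, and for systems are new. The Lane--Emden system, where $p_{11}=p_{22}=0$, is not covered.

As in the arguments of Obata \cite{O} and Jerison--Lee, rigidity comes from an identity whose terms are all nonnegative. Ours lives on the Siegel domain, to which we extend $\log u_{i}$ as a plurisubharmonic function. We obtain a bubble as a limit of rescalings of the solution, and then show that bubbles are isolated. The last step adapts to systems the isolation argument of J.~Li \cite{Li}. The use of extra dimensions and of the Siegel domain goes back, for linear equations, to \cite{CS,FGMT}, and the use of homogeneous functions to \cite{F}.

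Section 2 introduces the extension operator and proves the identities. Theorem \ref{main} is proved in Section 3. The appendix contains the facts on Riesz potentials that we need.

\section{The basic identities}

Put $m=n+1$ and
\[
\Omega=\{(z,w)\in\CC^{n}\times\CC:\ h:=\re w-|z|^{2}>0\}.
\]
Writing $w=|z|^{2}+h+\sqrt{-1}\,t$ identifies $\overline{\Omega}$ with $\HH^{n}\times[0,\infty)$. Let $x^{0}\in\HH^{n}$ be the projection of $x\in\overline\Omega$. Translations and dilations of $\HH^{n}$ act on $\Omega$ by complex affine maps. For $x=(z,w)$ and $y=(z',w')$ let
\[
K(x,y)=w+\bar w'-2z\cdot\bar z' .
\]
Then $|K(x,y)|\approx d(x^{0},y^{0})^{2}+h(x)+h(y)$ and $|K(x,y)|\geq h(y)$, and $|K|=d^{2}$ on the boundary. Here $\lesssim$ and $\approx$ denote inequalities up to constant factors. We abbreviate plurisubharmonic to psh, and call $F$ log-psh if $\log F$ is psh.

To give a function $F$ on $\Omega$ the \emph{weight} $c>0$ is to identify it with the homogeneous function $|x_{0}|^{-2c}F(z/x_{0},w/x_{0})$ on the cone
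\[
\{X=(x_{0},z,w)\in\CC^{m+1}:\ \langle X,X\rangle:=\re(w\bar x_{0})-|z|^{2}>0\}.
\]
A positive function $F$ is log-psh if and only if this homogeneous function is psh. Indeed, in the latter case $F|e^{g}|^{2}$ is psh for every holomorphic $g$. A \emph{Hessian operator} is a constant linear combination of the $\partial^{2}/\partial X_{j}\partial\bar X_{k}$. It raises the weight by one. We need two of them:
\[
A=\partial_{w}\partial_{\bar w},\qquad\Box=2(\partial_{x_{0}}\partial_{\bar w}+\partial_{w}\partial_{\bar x_{0}})-\sum_{j}\partial_{z_{j}}\partial_{\bar z_{j}} .
\]
For $\sigma\geq0$, real $\varphi$ and $Z_{j}=\partial_{z_{j}}+2\bar z_{j}\partial_{w}$, set
\[
D^{\sigma}\varphi=\sum_{j}\partial\bar\partial\varphi(Z_{j},\bar Z_{j})+(4h+\sigma)\varphi_{w\bar w},\qquad
\Gamma^{\sigma}(\varphi)=\sum_{j}|Z_{j}\varphi|^{2}+(4h+\sigma)|\varphi_{w}|^{2}.
\]
The operator $D^{\sigma}$ is elliptic in $\Omega$ and nonnegative on psh functions. In weight $c$, Euler's relation $x_{0}\partial_{x_{0}}=-c-z\cdot\partial_{z}-w\partial_{w}$ gives $\Box=-D^{0}-2c\,\partial_{h}$, where $\partial_{h}=\partial_{w}+\partial_{\bar w}$. So for $U=e^{c\varphi}$ of weight $c$,
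\begin{equation}\label{tau}
\tau^{\sigma}(U):=\frac{(\Box-\sigma A)U}{c^{2}U}=-\frac{1}{c}D^{\sigma}\varphi-\Gamma^{\sigma}(\varphi)-2\partial_{h}\varphi .
\end{equation}

\begin{proposition}\label{chain}
Let $U_{j}=e^{a_{j}\varphi_{j}}$ have weight $a_{j}$, and let $F=U_{1}^{p_{1}}U_{2}^{p_{2}}$ have weight $b$. Set $\theta_{j}=p_{j}a_{j}/b$ and $\theta_{0}=1-\theta_{1}-\theta_{2}$. Then
\begin{equation}\label{id}
\begin{split}
\tau^{\sigma}(F)={}&\sum_{j=1}^{2}\theta_{j}\tau^{\sigma}(U_{j})+\sum_{j=1}^{2}\theta_{j}\Big(\frac{1}{a_{j}}-\frac{1}{b}\Big)D^{\sigma}\varphi_{j}\\
&+\theta_{1}\theta_{2}\Gamma^{\sigma}(\varphi_{1}-\varphi_{2})+\theta_{0}\sum_{j=1}^{2}\theta_{j}\Gamma^{\sigma}(\varphi_{j}).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Apply \eqref{tau} to $F=e^{b\varphi}$ with $\varphi=\theta_{1}\varphi_{1}+\theta_{2}\varphi_{2}$. The second line of \eqref{id} equals $\sum\theta_{j}\Gamma^{\sigma}(\varphi_{j})-\Gamma^{\sigma}(\varphi)$.
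\end{proof}

Next we extend $I_{\lambda}$ to $\overline\Omega$ in a way that is compatible with Hessian operators. For the rest of this section let
\[
a=\lambda/4\in(0,m/2),\qquad b=m-a,\qquad s=b-a>0 .
\]
We regard functions on $\overline{\Omega}$ also as functions on $\HH^{n+2}=\HH^{n}\times\CC^{2}$, by putting $h=|z''|^{2}$ for $z''\in\CC^{2}$. Haar measure then becomes a multiple of $h\,dz\,dt\,dh$. The distance $\hat d$ of $\HH^{n+2}$ satisfies $|K(x,y)|\leq\hat d^{2}+2\sqrt{h(x)h(y)}$ and $\sqrt{h(y)}\leq\sqrt{h(x)}+\hat d$. Hence
\begin{equation}\label{far}
|K(x,y)|\lesssim\hat d(x,y)^{2}\quad\text{if }\hat d(x,y)\geq\tfrac12\sqrt{h(x)} .
\end{equation}
Define
\begin{align*}
RF(x)&=\int_{\HH^{n+2}}\hat d(x,y)^{-4a-4}F(y)\,dy,\\
GF(x)&=\int_{\HH^{n}}|K(x,y)|^{-2a}F(y)\,dy+k_{1}h(x)\,R(F/h)(x).
\end{align*}
The last term is taken to be zero on the boundary, so $GF=I_{\lambda}F$ there. The constant $k_{1}>0$ is fixed in the next proof. We give $F$ the weight $b$ and $GF$ the weight $a$.

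In the linear coordinates $X_{0}=\frac{x_{0}+w}{2}$, $X'=(z,\frac{x_{0}-w}{2})$ we have $\langle X,X\rangle=|X_{0}|^{2}-|X'|^{2}$. By restriction to $X_{0}=1$, a function with a weight becomes a function on the unit ball $\mathbb{B}\subset\CC^{m}$. This is the Cayley transform. On $\mathbb{B}$ we write $h=1-|\zeta|^{2}$. The point of $\mathbb{S}=\partial\mathbb{B}$ corresponding to infinity is denoted by $e$.

\begin{lemma}\label{ball}
There are $k_{1},k_{2}>0$ such that, in the ball picture, the following hold.
\begin{enumerate}
\item $G$ is bounded on $C(\overline{\mathbb{B}})$ and preserves log-psh functions.
\item If $F\in C(\overline{\mathbb{B}})\cap C^{2}(\mathbb{B})$ and $\int_{\mathbb{B}}h(|\partial F|+|\partial\bar\partial F|)<\infty$, then $HGF=k_{2}R(HF)$ as distributions in $\mathbb{B}$, for every Hessian operator $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma>0$ let $\nu_{\gamma}$ be the probability measure on $\mathbb{B}$ with density proportional to $h^{\gamma-1}$, and let $\nu_{0}$ be the uniform probability measure on $\mathbb{S}$. Write $(c)_{j}=c(c+1)\cdots(c+j-1)$. For $(\epsilon,c)=(0,a)$ and $(\epsilon,c)=(2,a+1)$ put
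\[
T^{\epsilon}F(\zeta)=\sum_{j\geq0}\frac{(c)_{j}^{2}}{j!\,(m+\epsilon)_{j}}\,h(\zeta)^{j}\int\frac{F(\eta)\,d\nu_{j+\epsilon}(\eta)}{|1-\zeta\cdot\bar\eta|^{2c+2j}} .
\]
Consider the kernel $|1-\zeta\cdot\bar\eta-\zeta''\cdot\bar\eta''|^{-2a-2}$ on the unit sphere of $\CC^{m}\times\CC^{2}$. Expand it in $\zeta''\cdot\bar\eta''$, average over the direction of $\eta''$, and use $h\,d\nu_{\gamma}=\frac{\gamma}{m+\gamma}d\nu_{\gamma+1}$. The result is $T^{2}$. Thus $T^{2}$ is a positive multiple of $R$ in the ball picture. Comparing the two series gives
\[
T^{0}F=\int_{\mathbb{S}}\frac{F(\eta)\,d\nu_{0}(\eta)}{|1-\zeta\cdot\bar\eta|^{2a}}+\frac{a^{2}}{m(m+1)}\,h\,T^{2}(F/h).
\]
So $k_{1}$ can be chosen to make $G$ a positive multiple of $T^{0}$.

Since $\int|1-\zeta\cdot\bar\eta|^{-2c}d\nu_{\gamma}=\sum_{l}\frac{(c)_{l}^{2}}{l!(m+\gamma)_{l}}|\zeta|^{2l}$, the binomial theorem yields
\[
T^{\epsilon}1=\sum_{j,l}\frac{(c)_{j+l}^{2}}{(m+\epsilon)_{j+l}}\,\frac{h^{j}|\zeta|^{2l}}{j!\,l!}=\sum_{k}\frac{(c)_{k}^{2}}{k!\,(m+\epsilon)_{k}}=:C_{\epsilon}.
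\]
This constant is finite because $m+\epsilon-2c=s>0$.

For $\langle P,P\rangle=1$ let $\beta_{P}=|\langle X,P\rangle|^{-2}$. There is an automorphism $\Phi$ of $\mathbb{B}$ with $|1-\Phi\zeta\cdot\overline{\Phi\eta}|^{2}=\beta_{P}(\zeta)\beta_{P}(\eta)|1-\zeta\cdot\bar\eta|^{2}$ and $\Phi^{*}\nu_{\gamma}=\beta_{P}^{m+\gamma}\nu_{\gamma}$. Changing variables in each term of $T^{\epsilon}1$, we get
\[
T^{0}\beta_{P}^{b}=C_{0}\beta_{P}^{a},\qquad T^{2}\beta_{P}^{b+1}=C_{2}\beta_{P}^{a+1}.
\]
Moreover $H\beta_{P}^{c}=c^{2}C(H,P)\beta_{P}^{c+1}$, where $C(H,P)$ does not depend on $c$. Therefore
\[
HT^{0}F=\frac{a^{2}C_{0}}{b^{2}C_{2}}\,T^{2}HF
\]
for $F=\beta_{P}^{b}$. These functions span a dense subspace of $C^{2}(\overline{\mathbb{B}})$, since the Taylor coefficients of $|1-\zeta\cdot\bar\xi|^{-2b}$ at $\xi=0$ give all monomials in $\zeta,\bar\zeta$. Both operators are bounded in the supremum norm. So $G$ preserves $C(\overline{\mathbb{B}})$, and (2) holds on $C^{2}(\overline{\mathbb{B}})$. For general $F$ apply this to $F(r\,\cdot)$ and let $r\uparrow1$. Then $H(F(r\,\cdot))\to HF$ in $L^{1}(\nu_{2})$, and $T^{2}$ is bounded on that space.

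Taking $H=\partial_{\xi}\bar\partial_{\xi}$ with $\xi\in\CC^{m+1}$ shows that $G$ maps smooth log-psh functions to log-psh functions. A continuous log-psh function is a uniform limit of smooth ones: add a small constant, dilate and mollify. This proves (1).
\end{proof}

We must allow a singularity at $e$.

\begin{definition}
A positive continuous function $F$ on $\overline{\Omega}$ is \emph{admissible} if it is smooth and log-psh in $\Omega$, its boundary values have polynomial growth, and $\int_{\HH^{n}}(1+|w|)^{-2a}F<\infty$.
\end{definition}

The slices $\{w=\mathrm{const}\}$ of $\overline{\Omega}$ are closed balls in $\CC^{n}$ with boundary in $\HH^{n}$. On a slice, a continuous psh function is bounded by its boundary maximum, and its mean is at most its boundary mean. The first fact shows that an admissible $F$ has polynomial growth on $\overline{\Omega}$. The second gives
\begin{equation}\label{slice0}
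\int_{\Omega}\psi(w)F\,dz\,dt\,dh\leq\frac1n\int_{\HH^{n}}\psi(w)\,(\re w)\,F\,dz\,dt\qquad\text{for all }\psi\geq0 .
\end{equation}
If $x^{0}=0$, then $K(x,\cdot)$ is a function of the second coordinate alone. After a translation we therefore obtain, for all $x\in\Omega$,
\begin{equation}\label{slice}
\int_{\Omega}|K(x,\cdot)|^{-2a-1}F\,dz\,dt\,dh\leq\frac1n\int_{\HH^{n}}|K(x,\cdot)|^{-2a}F .
\end{equation}

\begin{proposition}\label{comm}
Let $F$ be admissible, $\kappa\geq0$ and $U=\kappa+GF$. Then $U$ is continuous on $\overline{\Omega}$, and smooth and log-psh in $\Omega$. At every point of $\Omega$,
\[
AU=k_{2}R(AF),\qquad\text{and}\qquad\Box U=k_{2}R(\Box F)\ \text{ provided }\Box F\geq0 .
\]
\end{proposition}

\begin{proof}
By \eqref{far} and \eqref{slice}, $U$ is finite. Its regularity follows from Lemma \ref{reg} in the appendix. For large fixed $N$, the log-psh functions
\begin{equation}\label{approx}
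F^{\delta}=|1+\delta w|^{-N}F
\end{equation}
are continuous on $\overline{\mathbb{B}}$ in the ball picture, and they increase to $F$ as $\delta\downarrow0$. So $U$ is log-psh by Lemma \ref{ball}.

Let $H$ be $A$ or $\Box$. Both annihilate $\kappa$. Let $\chi_{L}=\chi(|w|/L)$, where $\chi\geq0$ is a smooth nonincreasing cutoff equal to $1$ near $0$. The functions $F$ and $F^{2}$ are psh and locally bounded on $\overline\Omega$. By Green's formula, $h|\partial\bar\partial F|$ and $h|\partial F|^{2}$ are locally integrable up to the boundary. Thus Lemma \ref{ball} applies to $\chi_{L}F$:
\[
HG(\chi_{L}F)=k_{2}R(\chi_{L}HF)+k_{2}R([H,\chi_{L}]F).
\]
The commutator is supported where $|w|\approx L$. After dilating this region to unit size, it is $L^{-1}$ or $L^{-2}$ times a fixed first order operator. Integrate by parts once. There is no boundary term, because the measure carries the factor $h$. Locally uniformly in $x$ we get
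\[
|R([H,\chi_{L}]F)(x)|\lesssim L^{-2a-2}\int_{|w|\approx L}F\,dz\,dt\,dh,
\]
and this tends to $0$ by \eqref{slice}. The other two terms converge as distributions by monotone convergence, since $F\geq0$ and $HF\geq0$. Both sides of the resulting identity are continuous in $\Omega$.
\end{proof}

\section{Proof of the main theorem}

Let $a_{i},b_{i},s_{i},G_{i},R_{i}$ be the objects attached to $\lambda_{i}$. Put $\theta_{ij}=p_{ij}a_{j}/b_{i}$ and $\theta_{i0}=1-\theta_{i1}-\theta_{i2}$. The last condition in \eqref{hyp} says that $\theta_{i0}\geq0$. Also $a_{j}<m/2<b_{i}$ for all $i,j$. Hence \emph{every coefficient in \eqref{id} is nonnegative}.

In order to take limits we now allow $c_{i}=0$ in \eqref{sys}. The form of the system is preserved by translations, by dilations, and by multiplying each $u_{i}$ by a positive constant. We call the result of such operations a \emph{rescaling}. Convergence of solutions means locally uniform convergence together with convergence of the $c_{i}$. Put $W_{i}=f_{i}/u_{i}$.

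\begin{definition}
A positive continuous solution of \eqref{sys} is \emph{tame} if $W_{1},W_{2}$ are bounded and $(c_{1},c_{2})\neq(0,0)$.
\end{definition}

A tame solution is not constant, because $I_{\lambda}1=\infty$. It has polynomial growth. Indeed, Lemma \ref{harn} gives $u_{i}(x)\lesssim\int_{B(x,1)}u_{i}$, and \eqref{mean} gives $\int_{B(0,r)}u_{i}\lesssim r^{Q}u_{i}(0)$. Until the end of Proposition \ref{limit} we fix a tame solution, and constants may depend on it.

\begin{proposition}\label{ext}
The $u_{i}$ have positive continuous extensions $U_{i}$ to $\overline{\Omega}$, smooth and log-psh in $\Omega$, such that with $F_{i}=c_{i}U_{1}^{p_{i1}}U_{2}^{p_{i2}}$,
\[
U_{i}=\kappa_{i}+G_{i}F_{i},\qquad\Box U_{i}\geq0,\qquad\Box F_{i}\geq0 .
\]
\end{proposition}

\begin{proof}
Let $U_{i}^{0}=\kappa_{i}+\int_{\HH^{n}}|K(\cdot,y)|^{-2a_{i}}f_{i}(y)\,dy$. It is log-psh, has boundary values $u_{i}$, and satisfies $\Box U_{i}^{0}=0$. Given $U^{k}$, form the monomials $F_{i}^{k}$ and put $U_{i}^{k+1}=\kappa_{i}+G_{i}F_{i}^{k}$. Inductively, $F_{i}^{k}$ is zero or admissible, has boundary values $f_{i}$, and satisfies $\Box F_{i}^{k}\geq0$ by \eqref{id}. By Proposition \ref{comm}, $U_{i}^{k+1}$ is then log-psh with $\Box U_{i}^{k+1}\geq0$.

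Since $U^{1}\geq U^{0}$, the sequence increases. It is locally bounded by the maximum principle on slices. Its limit solves $U_{i}=\kappa_{i}+G_{i}F_{i}$, and has the stated regularity by Lemma \ref{reg}. The remaining properties pass to the limit.
\end{proof}

We extend $W_{i}$ to $\overline\Omega$ by $W_{i}=F_{i}/U_{i}$.

\begin{lemma}\label{est}
For each $L$ we have $U_{i}(y)\leq C_{L}U_{i}(x)$ whenever $|K(x,y)|\leq L(1+h(y))$. Moreover
\begin{equation}\label{bounds}
W_{i}\lesssim(1+h)^{-s_{i}},\qquad AU_{i}\lesssim(1+h)^{-2}U_{i},\qquad AF_{i}\lesssim(1+h)^{-2}F_{i}.
\end{equation}
\end{lemma}

\begin{proof}
Let $r=(1+h(x))^{1/2}$. We first show that
\begin{equation}\label{size}
U_{i}(x)\approx\kappa_{i}+\int_{\HH^{n}}(1+|K(x,y)|)^{-2a_{i}}f_{i}(y)\,dy .
\end{equation}
The lower bound is clear. By \eqref{mean}, the right side is comparable to the mean of $u_{i}$ over $B(x^{0},Cr)$. We may assume $x^{0}=0$. If $h(x)\leq1$, the upper bound follows from the maximum principle on the slice through $x$ and Lemma \ref{harn}. If $h(x)\geq1$, apply the mean value inequality on $\{|z|\leq cr,\ |w-w(x)|\leq cr^{2}\}$ and then \eqref{slice0}. This proves \eqref{size}, and the first assertion follows from it.

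For $h(x)\geq1$ the same argument gives
\[
F_{i}(x)\lesssim r^{-Q}\int_{B(x^{0},Cr)}f_{i}\lesssim r^{-2s_{i}}U_{i}(x).
\]
For $h(x)\leq1$ we have $W_{i}(x)\approx W_{i}(x^{0})$. This proves the bound on $W_{i}$.

Since the $U_{j}$ are log-psh, $AF_{i}\lesssim F_{i}\sum_{j}AU_{j}/U_{j}$. On the ball of radius $r/2$ about a lift of $x$ to $\HH^{n+2}$ we have $U_{j}\approx U_{j}(x)$ and $W_{j}\lesssim r^{-2s_{j}}$. By Proposition \ref{comm}, Lemma \ref{harn} applies after a dilation to the pair $AU_{j}/U_{j}(x)$. It remains to bound the infimum of $AU_{j}$ on the ball of radius $r/4$. The image of this ball in $\overline\Omega$ contains a disc in the $w$ direction of radius $\approx r^{2}$. By Green's formula, the mean of $AU_{j}$ over the concentric disc of half the radius is $\lesssim r^{-4}U_{j}(x)$. This proves \eqref{bounds}.
\end{proof}

In the next two lemmas we fix $i$ with $c_i>0$ and omit it from the notation.

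\begin{lemma}\label{inter}
With $\gamma=\min(s,1)$ we have $h^{s}W\lesssim\big(h\,\tau^{0}(U)\big)^{\gamma}$ in $\Omega$.
\end{lemma}

\begin{proof}
We prove this with a constant depending only on $n$ and $a$. By scaling it suffices to treat $x=(0,1)$, the center of $\mathbb{B}$. In the ball picture and in weight $b$,
\[
\Box=(\zeta\cdot\partial+b)(\bar\zeta\cdot\bar\partial+b)-\Delta,\qquad\Delta=\sum_j\partial_{j}\bar\partial_{j}.
\]
Integration by parts gives, for $\Phi\in C^{2}(\overline{\mathbb{B}})$ and $\alpha>0$,
\begin{equation}\label{parts}
\int_{\mathbb{B}}h^{\alpha}\,\Box\Phi=\int_{\mathbb{B}}\big[(a+\alpha)^{2}h^{\alpha}+\alpha(s-\alpha)h^{\alpha-1}\big]\Phi .
\end{equation}
Take $\Phi=F(r\,\cdot)$ with $r<1$. Then
\[
\Box\Phi=(\Box F)(r\,\cdot)+(1-r^{2})(\Delta F)(r\,\cdot)\geq0 .
\]
Subharmonicity and \eqref{approx} give $\int_{\mathbb{S}}\Phi\leq\int_{\mathbb{S}}F\lesssim U(x)$. Hence $\int h\Delta\Phi\lesssim U(x)$, and letting $\alpha\to0$ in \eqref{parts} gives $\int\Box\Phi\lesssim U(x)$. By Proposition \ref{comm},
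\[
\limsup_{r\to1}\int h\,\Box\Phi\leq\int h\,\Box F\lesssim\Box U(x).
\]
Now use subharmonicity, \eqref{parts} with $\alpha=\gamma\leq s$, and H\"older's inequality:
\[
F(x)\lesssim\int h^{\gamma}\Phi\lesssim\int h^{\gamma}\,\Box\Phi\leq\Big(\int h\,\Box\Phi\Big)^{\gamma}\Big(\int\Box\Phi\Big)^{1-\gamma}.
\]
Let $r\to1$.
\end{proof}

\begin{lemma}\label{small}
We have $RF\lesssim U$ in $\Omega$. Moreover, given $L,\varepsilon>0$, there is $\delta>0$ with the following property. If $W\leq\delta$ and $\tau^{0}(U)\leq L(1+h)^{-2}$ on a Borel set $E\subset\Omega$, then $R(F1_{E})\leq\varepsilon U$ in $\Omega$.
\end{lemma}

\begin{proof}
For any Borel set $E$, let $M_{j}$ be the supremum of $h^{s}W$ over $E\cap\{2^{j}\leq h<2^{j+1}\}$, $j\in\mathbb{Z}$. Fix $x\in\Omega$ and $0<\eta\leq1$, and split the integral $R(F1_{E})(x)$ into three parts.

The region $\hat d(x,y)\leq\frac12\sqrt{h(x)}$ contributes at most $CU(x)\sup_{j}M_{j}$, by Lemma \ref{est}. Outside this region the kernel is $\lesssim|K|^{-2a-2}$ by \eqref{far}. There the points with $h(y)\leq\eta|K(x,y)|$ contribute at most $C\eta U(x)$, by \eqref{slice}. For $\eta=1$ no other points remain, so $RF\lesssim U$ follows from \eqref{bounds}.

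At the remaining points $U(y)\leq C_{\eta}U(x)$. Those with $h(y)\approx2^{j}$ form a set of measure at most $C_{\eta}2^{j(m+2)}$, on which the kernel is $\lesssim2^{-j(2a+2)}$. As $m-2a=s$, we conclude that
\[
R(F1_{E})\leq\Big(C\eta+C_{\eta}\sum_{j}M_{j}\Big)U .
\]
Under the hypotheses on $E$, Lemma \ref{inter} gives $M_{j}\lesssim\min(\delta2^{js},L^{\gamma}2^{-j\gamma})$. So $\sum M_{j}\to0$ as $\delta\to0$. Choose first $\eta$ and then $\delta$.
\end{proof}

\begin{proposition}\label{limit}
We have $\theta_{10}=\theta_{20}=0$. Some sequence of rescalings of the tame solution converges to a solution $(\alpha_{1}\beta^{a_{1}},\alpha_{2}\beta^{a_{2}})$, where $\beta$ is a bubble and both limiting coefficients $c_{i}$ are positive.
\end{proposition}

\begin{proof}
Write $U_{j}=e^{a_{j}\varphi_{j}}$, and define $\tau^{\sigma}(F_{i})$ using the monomial without its coefficient $c_{i}$. Let
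\[
\sigma_{*}=\sup\{\sigma\geq0:\ \tau^{\sigma}(U_{1})\geq0\text{ and }\tau^{\sigma}(U_{2})\geq0\text{ in }\Omega\}.
\]
The set contains $0$. If $\sigma_{*}=\infty$, then $AU_{j}=0$, so $\partial_{w}\varphi_{j}=0$ because $\varphi_{j}$ is psh. Then \eqref{tau} forces $\varphi_{1},\varphi_{2}$ to be constant, which is impossible. So $\sigma_{*}<\infty$. For $\sigma=\sigma_{*}$ every term on the right of \eqref{id} is nonnegative.

\emph{Step 1: points of almost equality.} Let $\sigma_{*}<\sigma<\sigma_{*}+1$. The constants in this step do not depend on $\sigma$. Put
\[
\omega_{i}=\sup_{\Omega}\big(-\tau^{\sigma}(U_{i})\big)_{+},\qquad E_{i}=\{\tau^{\sigma}(F_{i})<0\}.
\]
The $\omega_{i}$ are finite by \eqref{bounds}, and they are not both zero. By \eqref{id}, $-\tau^{\sigma}(F_{i})\leq\sum_{j}\theta_{ij}\omega_{j}$. So Proposition \ref{comm} gives
\begin{equation}\label{omega}
\omega_{i}\leq C\,(\theta_{i1}\omega_{1}+\theta_{i2}\omega_{2})\,\sup_{\Omega}\frac{R_{i}(F_{i}1_{E_{i}})}{U_{i}} .
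\end{equation}
If $p_{22}=0$, this and Lemma \ref{small} give $\omega_{2}\leq C\omega_{1}$. Hence in all cases there is an index $i$ with $p_{ii}>0$ and $\omega_{1}+\omega_{2}\leq C\omega_{i}$. For this $i$ the supremum in \eqref{omega} is bounded below by a positive constant; in particular $c_i>0$. On $E_{i}$, by \eqref{id} and \eqref{bounds},
\[
\theta_{ii}\tau^{0}(U_{i})\leq\tau^{0}(F_{i})<\frac{\sigma AF_{i}}{b_{i}^{2}F_{i}}\lesssim(1+h)^{-2}.
\]
By Lemma \ref{small} there is a point $x\in E_{i}$ with $W_{i}(x)>\delta$, where $\delta>0$ is independent of $\sigma$. By \eqref{bounds}, $h(x)\leq C$. Furthermore
\[
0\leq\theta_{ii}\tau^{\sigma_{*}}(U_{i})(x)\leq\tau^{\sigma_{*}}(F_{i})(x)\leq C(\sigma-\sigma_{*}).
\]

\emph{Step 2: the limit.} Let $\sigma\downarrow\sigma_{*}$ along a sequence for which $i$ is fixed, and let $x_{k}$ be the points just found. Translate $x_{k}^{0}$ to the origin and divide each component by its value there. Call the resulting functions $U_{j}^{k}$ and $F_{j}^{k}$. The points $x_{k}$ now stay in a compact subset of $\overline{\Omega}$. By Lemmas \ref{est}, \ref{cpt} and \ref{reg}, a subsequence converges locally uniformly on $\overline{\Omega}$ to positive functions $U_{j}^{\infty}=e^{a_{j}\varphi_{j}^{\infty}}$ whose boundary values solve a system \eqref{sys}. Since $W_{i}(x_{k})>\delta$, we have $c_{i}^{\infty}>0$. So the limit is not constant.

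The kernel of $R_{i}$ is bounded below on compact sets, and $\tau^{\sigma_{*}}(U_{i}^{k})(x_{k})\to0$. By Proposition \ref{comm}, $\tau^{\sigma_{*}}(F_{i}^{k})\to0$ in $L_{\mathrm{loc}}^{1}(\Omega)$. As $\theta_{i1},\theta_{i2}>0$, identity \eqref{id} shows that for $j=1,2$,
\[
\tau^{\sigma_{*}}(U_{j}^{k}),\quad D^{\sigma_{*}}\varphi_{j}^{k},\quad\Gamma^{\sigma_{*}}(\varphi_{1}^{k}-\varphi_{2}^{k})\ \longrightarrow\ 0\quad\text{in }L_{\mathrm{loc}}^{1}(\Omega).
\]
Thus the psh functions $\varphi_{1}^{\infty},\varphi_{2}^{\infty}$ are pluriharmonic, they differ by a constant, and $\tau^{\sigma_{*}}(U_{j}^{\infty})=0$. Neither is constant on the boundary, so $c_{1}^{\infty},c_{2}^{\infty}>0$. Proposition \ref{comm} now gives $\tau^{\sigma_{*}}(F_{j}^{k})\to0$ in $L_{\mathrm{loc}}^{1}$ for both $j$. By \eqref{id}, $\theta_{j0}\theta_{j1}\Gamma^{\sigma_{*}}(\varphi_{1}^{k})\to0$. Since $\varphi_{1}^{\infty}$ is not constant, $\theta_{j0}=0$.

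\emph{Step 3: the limit is a bubble.} As $\Omega$ is convex, $\varphi_{1}^{\infty}=-\log|g|^{2}$ with $g$ holomorphic and nowhere zero. Put $g_{0}=g-z\cdot g_{z}-wg_{w}$. By \eqref{tau}, the equation $\tau^{\sigma_{*}}(U_{1}^{\infty})=0$ reads
\begin{equation}\label{null}
|g_{z}|^{2}+\sigma_{*}|g_{w}|^{2}=4\re(g_{0}\overline{g_{w}}).
\end{equation}
With $g_{1}=g_{0}-\sigma_{*}g_{w}/4$ this becomes $|g_{z}|^{2}+|g_{1}-g_{w}|^{2}=|g_{1}+g_{w}|^{2}$. At a zero of $g_{1}+g_{w}$ we would have $g=0$. So $(g_{z},g_{1}-g_{w})/(g_{1}+g_{w})$ is a holomorphic map into a sphere, and is therefore constant.

It follows that $(g_{0},g_{z},g_{w})$ is a function $\psi$ times a constant vector. Hence $g=\psi\ell$ and $dg=\psi\,d\ell$ for an affine function $\ell$, and so $\psi$ is constant. By \eqref{null}, $g_{w}\neq0$, since $g$ is not constant. Thus $g$ is a multiple of $K(\cdot,y)$ for some $y\in\CC^{m}$, and \eqref{null} gives $h(y)=\sigma_{*}/4\geq0$. As $U_{1}^{\infty}$ is finite on the boundary, $h(y)>0$. So $|g|^{-2}$ restricts to a multiple of a bubble.
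\end{proof}

It remains to show that bubbles are isolated. For the CR Yamabe equation this is due to J.~Li \cite{Li}, and we follow his idea of testing the nonlinear remainder against a first spherical harmonic. In our case the remainder has no sign.

\begin{proposition}\label{isol}
Let $\theta_{10}=\theta_{20}=0$ and fix $c_{1},c_{2}>0$. Suppose that solutions $u^{k}$ of \eqref{sys}, with constants $\kappa_{i}^{k}\geq0$, converge to a solution $u^{\infty}=(\alpha_{1}\beta^{a_{1}},\alpha_{2}\beta^{a_{2}})$, where $\beta$ is a bubble. Then $u^{k}$ has the same form for large $k$.
\end{proposition}

\begin{proof}
We may assume $\beta=|1+w|^{-2}$. Since $u^{\infty}$ decays, its additive constants vanish. Regard $v_{i}=u_{i}^{k}/u_{i}^{\infty}-1$ as a function on $\mathbb{S}\setminus\{e\}$. Let $T_{i}$ be the operator on $\mathbb{S}$ with kernel proportional to $|1-\zeta\cdot\bar\eta|^{-2a_{i}}$ and $T_{i}1=1$. By the Cayley transform,
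\[
1+v_{i}=T_{i}\mu_{i},\qquad\mu_{i}=(1+v_{1})^{p_{i1}}(1+v_{2})^{p_{i2}}\nu_{0}+\hat\kappa_{i}\delta_{e},\qquad\hat\kappa_{i}\geq0 .
\]
As $k\to\infty$, $v_{i}\to0$ uniformly away from $e$. Evaluating the equation at $-e$ then shows that $\mu_{i}\to\nu_{0}$ in total variation. Fix $r$ with $1<r<\min_{i}m/(2a_{i})$. The operator $T_{i}$ maps measures boundedly into $L^{r}$ and is compact on $L^{r}$. In particular $v\to0$ in $L^{r}$.

Let $P=(p_{ij})$. We make two normalizations, using symmetries of the system that tend to the identity. First, we apply an automorphism of $\mathbb{B}$ to achieve
\begin{equation}\label{n1}
\int v_{1}\,\zeta\,d\nu_{0}=0 .
\end{equation}
This is possible by a degree argument. For $v=0$, the automorphism with parameter $\xi\in\mathbb{B}$ turns the integral into a positive multiple of $\xi$, and for general $v$ the error is $O(\|v\|_{L^{1}})$ when $|\xi|\leq\frac12$. The singular point moves, but it still tends to $e$. Second, if $\ker(I-P)=\RR\varrho\neq0$, we multiply $1+v_{i}$ by $\exp(t\varrho_{i})$, with $t$ small, to achieve
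\begin{equation}\label{n2}
\sum_i\varrho_{i}\int v_{i}\,d\nu_{0}=0 .
\end{equation}

Define the measures $N_{i}=\mu_{i}-(1+(Pv)_{i})\nu_{0}$. Then
\begin{equation}\label{lin}
v_{i}-T_{i}(Pv)_{i}=T_{i}N_{i}.
\end{equation}
On spherical harmonics of bidegree $(j,l)$, $T_{i}$ has the eigenvalue $\frac{(a_{i})_{j}(a_{i})_{l}}{(b_{i})_{j}(b_{i})_{l}}$; see \cite[Section 5]{FL}. Let $\Lambda_{jl}$ be the diagonal matrix of these two numbers. For $j+l=1$, the irreducible nonnegative matrix $\Lambda_{jl}P$ fixes the positive vector $(a_{1},a_{2})$. By the Perron--Frobenius theorem, its spectral radius is $1$, this eigenvalue is simple, and it has a positive left eigenvector $(\ell_{1},\ell_{2})$. For $j+l\geq2$ both entries of $\Lambda_{jl}$ are smaller, so the spectral radius is less than $1$.

The kernel of the left side of \eqref{lin} is therefore spanned by the constants in $\ker(I-P)$ and by the pairs $(a_{1}Y,a_{2}Y)$ with $Y$ linear. No nonzero element of it satisfies \eqref{n1} and \eqref{n2}. By compactness of the $T_{i}$,
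\begin{equation}\label{fred}
\|v\|_{L^{r}}\leq C\|N\|,
\end{equation}
where $\|N\|$ is the total variation. Testing \eqref{lin} against $\ell_{i}Y$ with $Y=\re\zeta\cdot\bar e$ gives
\begin{equation}\label{bal}
\sum_{i}\ell_{i}\frac{a_{i}}{b_{i}}\int Y\,dN_{i}=0 .
\end{equation}

Let $\Sigma$ be a small cap about $e$ on which $Y\geq\frac12$. Outside $\Sigma$ we have $|N_{i}|\leq o(1)|v|\nu_{0}$. Everywhere we have $N_{i}\geq-C|v|\nu_{0}$, because $(1+v_{1})^{p_{i1}}(1+v_{2})^{p_{i2}}\geq1-C|v|$. By H\"older's inequality and \eqref{fred}, the negative part of $N_{i}$ on $\Sigma$ has mass at most $C\nu_{0}(\Sigma)^{1-1/r}\|N\|$. So \eqref{bal} implies
\[
\|N\|\leq\big(C\nu_{0}(\Sigma)^{1-1/r}+o(1)\big)\|N\| .
\]
Taking $\Sigma$ small and then $k$ large gives $N=0$. By \eqref{fred}, $v=0$. Undoing the normalizations proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
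The function $M=\sum_{i}W_{i}^{1/(2s_{i})}$ is positive and continuous on $\HH^{n}$. We use the doubling argument of \cite{PQS}. For each $k$ there is $y_{k}$ with $M\leq2M(y_{k})$ on $B(y_{k},k/M(y_{k}))$, since otherwise we could construct a Cauchy sequence along which $M\to\infty$. Translate $y_{k}$ to $0$, dilate so that this ball becomes $B(0,k)$, and normalize $u_{i}(0)=1$. Then $M(0)=1$ and $M\leq2$ on $B(0,k)$. By Lemma \ref{cpt}, a subsequence converges to a tame solution.

By Proposition \ref{limit}, $\theta_{10}=\theta_{20}=0$, which is the asserted equality of exponents. By a diagonal argument, some rescalings $u^{k}$ of $u$ converge to a solution $(\alpha_{1}\beta^{a_{1}},\alpha_{2}\beta^{a_{2}})$, and their coefficients $c_{i}^{k}$ have positive limits.

Since the exponents are critical, a dilation followed by multiplication by suitable constants leaves $c_{1},c_{2}$ unchanged. Hence the vectors $(\log(c_{i}^{k}/c_{i}))_{i}$ lie in the range of $I-P$. Using a right inverse of $I-P$ on its range, we can multiply the $u_{i}^{k}$ by constants with positive limits so that $c_{i}^{k}=c_{i}$. By Proposition \ref{isol}, $u^{k}$ has the asserted form for large $k$, and therefore so does $u$. Finally $\kappa_{i}\leq\inf u_{i}=0$.
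\end{proof}

\section{Appendix}

We record here some standard properties of Riesz potentials. Formula \eqref{mean} and Lemma \ref{harn} hold on every Heisenberg group, in particular on $\HH^{n+2}$. If $v=\kappa+I_{\lambda}g$ with $\kappa,g\geq0$, Fubini's theorem gives
\begin{equation}\label{mean}
\frac{1}{|B(x,r)|}\int_{B(x,r)}v\ \approx\ \kappa+\int(r+d(x,y))^{-\lambda}g(y)\,dy\ \lesssim\ \inf_{B(x,r)}v .
\end{equation}

\begin{lemma}\label{harn}
Let $v_{i}=\kappa_{i}+I_{\lambda_{i}}g_{i}$ be finitely many functions with $\kappa_{i},g_{i}\geq0$, and let $v=\sum v_{i}$. If $g_{i}\leq Lv$ on $B(x,2)$ for all $i$, then
\[
\sup_{B(x,1)}v\leq C_{L}\sum_{i}\inf_{B(x,1)}v_{i}.
\]
\end{lemma}

\begin{proof}
Let $S$ be the sum of the infima. By \eqref{mean}, $\int_{B(x,2)}v\lesssim S$, and for $1\leq r<r'\leq2$,
\[
v\leq C(r,r')S+L\sum_{i}I_{\lambda_{i}}\big(v1_{B(x,r')}\big)\quad\text{on }B(x,r).
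\]
By Young's inequality, an $L^{q}$ bound on the larger ball gives a bound on the smaller ball in which $1/q$ is lowered by a fixed amount. Finitely many steps give the $L^{\infty}$ bound.
\end{proof}

\begin{lemma}\label{cpt}
Let $u^{k}$ be positive solutions of \eqref{sys} with constants $\kappa_{i}^{k},c_{i}^{k}\geq0$. Suppose that $u_{i}^{k}(0)=1$ and $W_{i}^{k}\leq L$ on $B(0,k)$. Then a subsequence converges to a positive solution of \eqref{sys} with $c_{i}=\lim c_{i}^{k}$ and some $\kappa_{i}\geq0$.
\end{lemma}

\begin{proof}
We have $c_{i}^{k}=W_{i}^{k}(0)\leq L$. Lemma \ref{harn}, applied to each component separately, gives locally uniform upper and lower bounds. The potential of the part of $f_{i}^{k}$ in a large ball is uniformly H\"older continuous. On a smaller ball, the potential of the remaining part has bounded logarithmic derivative. So a subsequence converges locally uniformly. Since $d(x,y)/d(0,y)\to1$ as $y\to\infty$, the limit solves \eqref{sys} with
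\[
\kappa_{i}=\lim_{r\to\infty}\lim_{k\to\infty}\Big(\kappa_{i}^{k}+\int_{d(0,y)>r}d(0,y)^{-\lambda_{i}}f_{i}^{k}(y)\,dy\Big).\qedhere
\]
\end{proof}

\begin{lemma}\label{reg}
\begin{enumerate}
\item Let $F_{k}\geq0$ be locally uniformly bounded on $\overline{\Omega}$, and let $GF_{k}$ be bounded at one point of $\Omega$. Then the $GF_{k}$ are locally uniformly bounded and equicontinuous on $\overline{\Omega}$.
\item If $F$ is admissible, then $GF$ is smooth in $\Omega$. So is every positive continuous solution of $U_{i}=\kappa_{i}+G_{i}(c_{i}U_{1}^{p_{i1}}U_{2}^{p_{i2}})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large set $\{|w|\leq L\}$ containing the given point, and a continuous compactly supported cutoff $\chi$ equal to $1$ on a neighborhood of it. For the part $(1-\chi)F_{k}$, both kernels in the definition of $G$ have bounded logarithmic derivatives on this set, uniformly in $y$. For the part $\chi F_{k}$, the first term of $G$ is a weakly singular integral of a bounded function. The second term is equicontinuous on compact subsets of $\Omega$ for the same reason. It is also bounded by $Ch\,R(\chi/h)$, which tends to $0$ locally uniformly at the boundary by Lemma \ref{ball}(1). This proves (1).

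The first term of $G$ is always smooth in $\Omega$. The operator $R$ has a kernel that is smooth off the diagonal, it commutes with left translations, and it maps bounded functions of compact support to H\"older continuous functions. The usual bootstrap with difference quotients proves (2).
\end{proof}

\end{document}
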